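\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheoremstyle{again}{\topsep}{\topsep}{\itshape}{}{\bfseries}{.}{ }{\thmname{#1}\thmnote{ #3}}
\theoremstyle{again}
\newtheorem{thmn}{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{Chain partitions of the Boolean lattice\\ with prescribed sizes and ranks}
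\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The chain sizes of any partition of $2^{[n]}$ into chains are dominated by those of the symmetric chain decomposition. In 1988, Griggs conjectured that every partition of the integer $2^n$ satisfying this condition is the list of sizes of some chain partition.

We prove this conjecture for all sufficiently large $n$. In fact, one may prescribe for every chain the exact set of levels it meets, provided that level $k$ is requested $\binom nk$ times for each $k$.
\end{abstract}

\section{Introduction}

By the theorems of Sperner \cite{Spe} and Dilworth, the least number of chains into which $2^{[n]}$ can be partitioned is $\binom{n}{\floor{n/2}}$. The best known optimal partition is the \textit{symmetric chain decomposition} of de Bruijn, Tengbergen and Kruyswijk \cite{BTK}, in which every chain consists of sets of sizes $k,k+1,\dots,n-k$ for some $k$. Let $\sigma_1\ge\sigma_2\ge\dots$ be the sizes of its chains, followed by zeros. A chain meets every level at most once, so $j$ chains cover at most
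\[
\sum_{k=0}^n\min\Big\{j,\binom nk\Big\}=\sigma_1+\dots+\sigma_j
\]
sets. Hence the sizes $\mu_1\ge\mu_2\ge\dots$ in any chain partition of $2^{[n]}$ are \textit{dominated} by $\sigma$, that is, $\mu_1+\dots+\mu_j\le\sigma_1+\dots+\sigma_j$ for all $j$. Griggs conjectured that there is no other restriction.

\begin{conjecture}[Griggs \cite{Gri}; see also {\cite[Conjecture 4.1]{STW}}]\label{conj}
If a partition $\mu_1\ge\dots\ge\mu_t$ of the integer $2^n$ is dominated by $\sigma$, then $2^{[n]}$ can be partitioned into chains of sizes $\mu_1,\dots,\mu_t$.
\end{conjecture}

Earlier work has concentrated on chains of nearly equal size. Answering questions of Sands and Griggs, Lonc \cite{Lon} showed that for $n\ge n_0(h)$ there is a partition in which all chains but at most one have size $h$. Tomon \cite{Tom2} proved that $n_0(h)=O(h^2)$. F\"uredi \cite{Fur} asked for a partition into $\binom n{\floor{n/2}}$ chains whose sizes differ by at most one. After results of Hsu, Logan, Shahriari and Towse \cite{HLST} and Tomon \cite{Tom1}, an asymptotic version was obtained by Sudakov, Tomon and Wagner \cite{STW}: there is a partition into this many chains in which almost every chain has $1+o(1)$ times the average size.

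We treat all sequences $\mu$, with exact sizes.

\begin{thm}\label{griggs}
Conjecture \ref{conj} holds for all sufficiently large $n$.
\end{thm}

This follows from a stronger statement, in the spirit of Baranyai's theorem \cite{Bar}. For a maximal chain $C$ in $2^{[n]}$, we write $C(k)$ for its member of size $k$.

\begin{thm}\label{ranks}
Let $n$ be sufficiently large, and let $R_0,\dots,R_n$ be subsets of a finite set $R$ with $|R_k|=\binom nk$. Then there are maximal chains $C_r$, $r\in R$, such that for every $k$ the map $r\mapsto C_r(k)$ is a bijection from $R_k$ to $\binom{[n]}k$.
\end{thm}

Thus the chains $\{C_r(k):k\text{ with }r\in R_k\}$ partition $2^{[n]}$, and each meets exactly the levels prescribed for it. We call the elements of $R$ \textit{rows}.

A chain is \textit{rank-symmetric} if it contains a set of size $n-k$ whenever it contains one of size $k$. Theorem \ref{ranks} also confirms, for large $n$, a conjecture of Tomon \cite{Tom3} on such chains.

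\begin{cor}\label{symm}
For sufficiently large $n$, there is a partition of $2^{[n]}$ into $\binom n{\floor{n/2}}$ rank-symmetric chains whose sizes differ by at most two.
\end{cor}

We have not estimated how large $n$ must be, and our proof says nothing about small $n$.

\medskip

Our argument resembles the method with which Gerbner, Nagy, Patk\'os and Vizer \cite{GNPV} prove supersaturation for monotone tree posets. They embed rank by rank, and judge a set $F$ by what a random chain from $F$ to $[n]$ is expected to meet. Supersets a bounded number of levels above $F$ are accounted for separately from the distant ones, each of which has very small weight. We use similar bookkeeping to grow all chains of a partition at once. Every row carries a random continuation, and we keep the expected number of relevant continuations through each set close to 1.

To cover a level exactly, we have to distort these random chains, and the distortions could accumulate over the levels. The main new observation is that they can be cancelled row by row. If a row prefers some elements in one step, then it can avoid them in the next step so that its distribution two levels up is exactly what it was before (Lemma \ref{swap}).

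We also use several well-known techniques. These are R\"odl's nibble \cite{Rod}, with weights readjusted between the rounds (compare the regularity boosting in \cite{GKLO}), comparison of graphs along short paths as in \cite{DSC}, and the hyperbolic cosine potential of Spencer \cite{Spen}.

Section 2 lists the known results we need and proves five lemmas. In Section 3 we first show how to turn suitable random chains into an exact cover, then deal with the levels close to $\emptyset$ and $[n]$, and finally deduce the results above.

\section{Preliminaries}

From now on $n$ is sufficiently large, and
\[
\eps=10^{-7},\qquad g=20,\qquad a=\floor{\eps n},\qquad b=n-a.
\]
Constants implicit in $O,\Omega,\Theta$ are absolute unless a subscript says otherwise. We put $\cL_k=\binom{[n]}k$ and $N_k=\binom nk$, and $\cL_k(A)$ denotes the family of $k$-sets comparable with $A$. Two $k$-sets are \textit{adjacent}, written $B\sim B'$, if $|B\cap B'|=k-1$. Sums over adjacent pairs run over ordered pairs. We write $A+z$ and $A-z$ for adding and deleting an element.

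\begin{lemma}[Local lemma, see \cite{AS}]\label{lll}
Suppose that each of finitely many events $E$ is mutually independent of the other events outside a set $\Gamma(E)$. If there are weights $x_E\in[0,1)$ with $\PP(E)\le x_E\prod_{E'\in\Gamma(E)}(1-x_{E'})$ for all $E$, then with positive probability none of the events occurs.
\end{lemma}

\begin{lemma}\label{conc}
(i) (Bernstein's inequality) If $Z$ is a sum of independent random variables with values in $[0,\beta]$, then $\PP(|Z-\EE Z|>t)\le2\exp\big(-\frac{t^2}{2\beta(\EE Z+t)}\big)$.

(ii) (Boucheron, Lugosi, Massart \cite{BLM}) Let $Z$ be a function of independent random variables $\xi=(\xi_1,\dots,\xi_m)$, and let $Z_i$ be its value after resampling $\xi_i$. If $\sum_i\EE[(Z-Z_i)^2\mid\xi]\le v$ always holds, then $\PP(|Z-\EE Z|>t)\le2e^{-t^2/(4v)}$.
\end{lemma}

Part (i) of the next lemma is the expander mixing lemma for two levels. It holds because the nonzero squared singular values of their inclusion matrix are $\binom{j-s}{i-s}\binom{n-i-s}{j-i}$ for $0\le s\le\min\{i,n-j\}$, see \cite[Chapter 6]{GM}.

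\begin{lemma}\label{spec}
(i) Let $i<j$, let $\cA\subseteq\cL_i$ and $\cB\subseteq\cL_j$ have densities $\alpha$ and $\beta$, and let $C$ be a uniformly random maximal chain. Then
\[
|\PP(C(i)\in\cA,\ C(j)\in\cB)-\alpha\beta|\le\sqrt{\frac{i(n-j)}{j(n-i)}}\,\sqrt{\alpha\beta}.
\]

(ii) (Sinclair, Jerrum \cite{SJ}) If a symmetric stochastic matrix $Y$ satisfies $\sum_{u\in S,v\notin S}Y(u,v)\ge\Phi\min\{|S|,|S^c|\}$ for all index sets $S$, then its second largest eigenvalue is at most $1-\Phi^2/2$.
\end{lemma}

Our first lemma finds disjoint chains when there is plenty of room.

\begin{lemma}\label{sparse}
Consider finitely many independent random chains $\cC_r$, not necessarily maximal. Suppose that the expected number of them containing any given $k$-set is at most $\delta_k$, where $\sum_k\delta_k\le1/20$. Then with positive probability they are pairwise disjoint and their union $\cO$ satisfies
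\[
|\cO\cap\cL_k(A)|\le12\delta_k|\cL_k(A)|+2\sqrt n\qquad\text{whenever }1\le\big||A|-k\big|\le g.
\]
\end{lemma}

\begin{proof}
We avoid two kinds of events. The first is that two given chains intersect. For the second, let $\cA=\cL_k(A)$ be one of the families in the statement, and put $\lambda=\delta_k|\cA|$ and $t=\lceil12\lambda+\sqrt n\rceil$. The event is that $t+1$ given chains all meet $\cA$.

Give an event $E$ involving $s$ chains the weight $2^s\PP(E)$. Any chain meets $n^{O(1)}$ of the families $\cA$, so the events involving $\cC_r$ have total weight at most
\[
\frac4{20}+\sum_\cA\PP(\cC_r\cap\cA\ne\emptyset)\frac{2^{t+1}\lambda^t}{t!}\le\frac15+n^{O(1)}2^{-\sqrt n}\le\frac12.
\]
The product in Lemma \ref{lll} is therefore at least $2^{-s}$, and that lemma applies.
\end{proof}

The next lemma rounds a fractional perfect matching while nearly preserving exponentially many linear functions. For a matrix $X$ we write $\varphi(X)=\sum_{u,v}\varphi(u,v)X(u,v)$.

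\begin{lemma}\label{perm}
Let $X$ be a doubly stochastic $N\times N$ matrix with $N\le2^n$ whose second largest singular value is at most $1-n^{-3}$. Given at most $4^n$ functions $\varphi:[N]^2\to[0,1]$, there is a permutation matrix $\Pi$ within the support of $X$ such that each of them satisfies
\[
|\varphi(\Pi)-\varphi(X)|\le n^{-3}\varphi(X)+n^{12}.
\]
\end{lemma}

\begin{proof}
Put $\ell=n^5$, $\lambda_\varphi=\frac12(\ell(\varphi(X)+\ell))^{-1/2}$ and $\Delta_\varphi=\varphi(\Pi)-\varphi(X)$. The support of $X$ contains a permutation matrix by Birkhoff's theorem. Choose one that minimizes $\sum_\varphi\cosh(\lambda_\varphi\Delta_\varphi)$, and relabel the columns so that it is the identity.

Give each closed walk $v_0,v_1,\dots,v_\ell=v_0$ the weight $\frac N\ell\prod_iX(v_{i-1},v_i)$. Every entry of $X^{\ell-1}$ is within $e^{-n^2/2}$ of $1/N$. So the total weight of the steps from $u$ to $v$ is
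\[
NX(u,v)X^{\ell-1}(v,u)=(1\pm Ne^{-n^2/2})X(u,v).
\]
Splitting the walks into simple cycles, loops included, we get positive weights $\omega_\gamma$ on cycles $\gamma$ of length at most $\ell$ with the same totals.

Switching $\Pi$ along $\gamma$ gives a permutation matrix within the support of $X$. It changes $\varphi(\Pi)$ by $p_\gamma-q_\gamma$, where $p_\gamma=\sum_{uv\in\gamma}\varphi(u,v)$ and $q_\gamma=\sum_{u\in\gamma}\varphi(u,u)$ lie in $[0,\ell]$. We have $\sum\omega_\gamma p_\gamma=\varphi(X)\pm1$ and $\sum\omega_\gamma q_\gamma=\varphi(\Pi)\pm1$. Hence
\[
\sum_\gamma\omega_\gamma(p_\gamma-q_\gamma)=-\Delta_\varphi\pm2,\qquad
\sum_\gamma\omega_\gamma(p_\gamma-q_\gamma)^2\le\ell(2\varphi(X)+|\Delta_\varphi|+2).
\]
No switch decreases the potential, and $\cosh(y+h)\le\cosh y+h\sinh y+h^2\cosh y$ for $|h|\le1$. Summing over $\gamma$ with weights $\omega_\gamma$ and writing $y_\varphi=\lambda_\varphi|\Delta_\varphi|$, we obtain
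\[
\sum_\varphi\Big(y_\varphi\sinh y_\varphi-\big(1+\tfrac12y_\varphi\big)\cosh y_\varphi\Big)\le0.
\]
Each summand is bounded below by an absolute constant, and is at least $e^{y_\varphi}$ if $y_\varphi$ is large. Thus $y_\varphi\le2n$ for all $\varphi$, and $|\Delta_\varphi|\le4n\sqrt{\ell(\varphi(X)+\ell)}\le n^{-3}\varphi(X)+n^{12}$.
\end{proof}

In the rest of this section $a\le k\le b$. For a real function $f$ on $\cL_k$ and $G\in\cL_{k+g}$, let $\bar f(G)$ be the mean of $f$ on $\cL_k(G)$, and put
\[
[f]=\max|f|+n\max|\bar f|,\qquad\cE(f)=n^{-2}\sum_{B\sim B'}|f(B)-f(B')|.
\]
If $f$ has sum zero, let $\|f\|$ be the least $\delta$ such that $|\langle f,\psi\rangle|\le\delta\cE(\psi)$ for all $\psi:\cL_k\to\mathbb R$. Here $\langle f,\psi\rangle=\sum_Bf(B)\psi(B)$.

\begin{lemma}\label{norm}
If $f$ has sum zero, then $\|f\|=O([f])$.
\end{lemma}

\begin{proof}
Let $\psi$ have mean $\psi_0$, and let $\tau$ be the mean of $|\psi(B)-\psi(B')|$ over adjacent pairs. Then $N_k\tau=O(\cE(\psi))$. If a random pair of $k$-sets has a permutation-invariant distribution and $|B\setminus B'|\le t$, then $\EE|\psi(B)-\psi(B')|\le t\tau$. Indeed, given their distance, each step of a random shortest path between them is a uniformly distributed adjacent pair.

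Let $B\subset G$ be a uniformly random pair of sizes $k$ and $k+g$. By the above and convexity,
\begin{equation}\label{poinc}
\EE|\psi(B)-\bar\psi(G)|\le g\tau,\qquad\EE|\bar\psi(G)-\psi_0|\le\EE|\psi(B)-\psi_0|\le n\tau.
\end{equation}
The lemma follows from the identity
\[
\langle f,\psi\rangle/N_k=\EE\big[f(B)(\psi(B)-\bar\psi(G))\big]+\EE\big[\bar f(G)(\bar\psi(G)-\psi_0)\big].\qedhere
\]
\end{proof}

Let $\cP\subseteq\cL_{k-1}$, $\cV\subseteq\cL_k$ and $\cW\subseteq\cL_{k+1}$. We call $(\cP,\cV,\cW)$ \textit{$c$-rich} if for all $B\sim B'$ in $\cL_k$ and all $D\sim D'$ in $\cL_{k+1}$, each of the following conditions holds for at least $cn$ elements $z$, called its \textit{witnesses}:
\begin{enumerate}[(a)]
\item $z\in B\cap B'$, both $B-z$ and $B'-z$ are in $\cP$, and $(B\cup B')-z\in\cV$;
\item $z\in D\cap D'$, and both $D-z$ and $D'-z$ are in $\cV$;
\item $z\notin B\cup B'$, both $B+z$ and $B'+z$ are in $\cW$, and $(B\cap B')+z\in\cV$.
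\end{enumerate}
A \textit{link} is an ordered pair $B\sim B'$ of members of $\cV$ with $B\cap B'\in\cP$.

\begin{lemma}\label{route}
Let $(\cP,\cV,\cW)$ be $c$-rich.

(i) If $f$ has sum zero and vanishes outside $\cV$, then $f=\sum_{A\in\cP}f_A$, where $f_A$ has sum zero, vanishes outside $\cV\cap\cL_k(A)$, and satisfies $\max|f_A|=O_c(\|f\|/n)$.

(ii) For every $\cB\subseteq\cV$ there are $\Omega_c(n)\min\{|\cB|,|\cV\setminus\cB|\}$ links from $\cB$ to $\cV\setminus\cB$.
\end{lemma}

\begin{proof}
For $\psi:\cV\to\mathbb R$ let $s=s(\psi)=n^{-2}\sum|\psi(B)-\psi(B')|$, summed over the links. We show that $\psi$ extends to $\cL_k$ with $\cE(\psi)=O_c(s)$.

Take $B\sim B'$ in $\cV$ and a witness $z$ of (a). Then $B''=(B\cup B')-z$ is linked to both $B$ and $B'$. Each link occurs in $O(n)$ of these two-step paths, so averaging over $z$ gives
\begin{equation}\label{r1}
\sum_{B\sim B'\text{ in }\cV}|\psi(B)-\psi(B')|=O_c(n^2s).
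\end{equation}
For $D\in\cL_{k+1}$ let $\chi(D)$ be the mean of $\psi$ on $\cV\cap\cL_k(D)$. This family has at least $cn$ members by (b), so \eqref{r1} implies
\begin{equation}\label{r2}
\sum_{B\in\cV}\ \sum_{D\in\cL_{k+1}(B)}|\psi(B)-\chi(D)|=O_c(ns).
\end{equation}
For $D\sim D'$, apply the triangle inequality along $\chi(D),\psi(D-z),\psi(D'-z),\chi(D')$ and average over the witnesses of (b). Each term of \eqref{r2} is used $O(n^2)$ times and each term of \eqref{r1} is used $O(n)$ times, with coefficient at most $1/(cn)$. Thus $\sum_{D\sim D'}|\chi(D)-\chi(D')|=O_c(n^2s)$.

For $B\notin\cV$ define $\psi(B)$ as the mean of $\chi$ on $\cL_{k+1}(B)$. By the last estimate, \eqref{r2} remains true when $B$ runs over all of $\cL_k$. Comparing $\psi(B)$ and $\psi(B')$ with $\chi(B\cup B')$ now gives $\cE(\psi)=O_c(s)$.

For (i), it follows that $\langle f,\psi\rangle\le\delta s(\psi)$ for all $\psi:\cV\to\mathbb R$, with $\delta=O_c(\|f\|)$. The right side is the support function of the compact convex set of all sums $\sum t_{B,B'}(\one_B-\one_{B'})$ over the links with $|t_{B,B'}|\le\delta/n^2$. So $f$ is such a sum, and we let $f_A$ collect the terms with $B\cap B'=A$.

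For (ii), extend $\psi=\one_\cB$. By \eqref{poinc},
\[
\min\{|\cB|,|\cV\setminus\cB|\}\le\sum_{B\in\cL_k}|\psi(B)-\psi_0|=O(n\cE(\psi))=O_c(ns).\qedhere
\]
\end{proof}

The last lemma cancels a change in one step of a random chain by a change in the next step. We write $(xQ)(D)=\sum_Bx(B)Q(B,D)$.

\begin{lemma}\label{swap}
Let $(\cP,\cV,\cW)$ be $c$-rich, $A\in\cL_{k-1}$ and $\cB=\cV\cap\cL_k(A)$. Let $x,y$ be probability distributions on $\cB$ with $y\ge c/n$ and $|y-x|\le\delta/n$ pointwise. For $B\in\cB$ let $Q(B,\cdot)$ be a probability distribution on $\cL_{k+1}(B)$ with values at most $1/(cn)$. Then there are functions $Q'(B,\cdot)$ on $\cL_{k+1}(B)$, each of sum 1, such that
\[
yQ'=xQ,\qquad\max|Q'-Q|=O_c(\delta/n),
\]
and $Q'(B,D)=0$ whenever $Q(B,D)=0$ and $D\notin\cW$.
\end{lemma}

\begin{proof}
Put $d=y-x$, and note that $|\cB|\ge cn$ by (c). For each unordered pair $B,B'\in\cB$, send a flow of value $(d(B)-d(B'))/|\cB|$ from $B$ to $B'$, divided equally among the paths $B,A+z,B'$ given by the witnesses of (c). The total flow $F$ is an antisymmetric function on $\cB\times\cB$. It satisfies $\sum_{B'}F(B,B')=d(B)$ and $|F|=O_c(\delta/n^2)$, and it vanishes unless $B\cup B'\in\cW$.

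For $B\in\cB$ and $D\in\cL_{k+1}(B)$, let $B'$ be the other $k$-set between $A$ and $D$, and put
\[
Q'(B,D)=\frac{x(B)Q(B,D)+F(B,B')}{y(B)},
\]
where $F(B,B')=0$ if $B'\notin\cB$. Then $Q'(B,\cdot)$ has sum 1. In $(yQ')(D)$ the terms $F(B,B')$ and $F(B',B)$ cancel. Finally, $|Q'-Q|\le(|d|Q+|F|)/y=O_c(\delta/n)$.
\end{proof}

\section{Proofs}

\subsection{From random chains to exact covers}

Suppose that for $a\le k\le b$ we are given a family $\cV_k\subseteq\cL_k$ and a set $S_k$ of rows with $|S_k|=|\cV_k|$. For all other $k$ put $\cV_k=\cL_k$ and $S_k=\emptyset$. In this subsection the rows are the at most $2^n$ elements of $\bigcup_kS_k$. A $k$-set is \textit{admissible} for $r$ if it belongs to $\cV_k$ or if $r\notin S_k$.

\begin{thm}\label{round}
Suppose that every row $r$ has a random maximal chain $C_r$ consisting of admissible sets, and that the following hold.
\begin{enumerate}[(A)]
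\item $\cV_k$ contains at least $9/10$ of the members of $\cL_k(A)$ whenever $|A|=k\pm1$.
\item If $B\subset D$ are admissible for $r$ and $|D|=|B|+1$, then $\PP(B,D\in C_r)$ is between $1/2$ and $2$ times its value for a uniformly random maximal chain.
\item For $a\le k\le b$, the function $f_k(B)=\sum_{r\in S_k}\PP(C_r(k)=B)-\one_{\cV_k}(B)$ on $\cL_k$ satisfies $[f_k]\le n^{-1/4}$.
\end{enumerate}
Then one can assign a maximal chain to each row so that, for every $a\le k\le b$, the $k$-sets of the rows in $S_k$ are exactly the members of $\cV_k$.
\end{thm}

\begin{proof}
By (A) and (B), an admissible $k$-set lies on $C_r$ with probability between $0.45/N_k$ and $2/N_k$. For admissible $B\subset D$ with $|D|=|B|+1$, let $K_r(B,D)=\PP(D\in C_r\mid B\in C_r)$. There is an absolute constant $0<\kappa<1$ such that $\kappa/n\le K_r(B,D)\le1/(\kappa n)$ for $a-3\le|B|\le b$. We replace $C_r$ by the Markov chain with transition probabilities $K_r$, which does not affect the hypotheses.

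We will choose an absolute constant $c_0>0$, then a sufficiently small constant $\eta>0$, and then a sufficiently large integer $T=T(\eta)$.

\medskip
\textbf{Plans and loads.} In step $k$, for $k=a-2,\dots,b$, we choose the $k$-set of every row. Before this step, row $r$ has a \textit{position} $A_r\in\cL_{k-1}$ and a probability distribution $p_r$ on the admissible members of $\cL_k(A_r)$. Its \textit{plan} is the random chain that leaves $A_r$ according to $p_r$ and then follows $K_r$.

Let $a\le j\le b$. If $|G|\in\{j-1,j\}$, then the \textit{load} $\Lambda_j(G)$ is the expected number of rows in $S_j$ whose plan contains $G$. If $|G|=j+g$, then the load $\Lambda_j(G)$ is the mean of $\Lambda_j$ on $\cL_j(G)$. There are at most $3\cdot2^n$ loads. Their \textit{nominal values} are obtained by using the chains $C_r$ as plans. All nominal values are $O(1)$, and that of $\Lambda_j(G)$ is $\Omega(1)$ for $G\in\cV_{j-1}$.

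The following will hold before step $k$.
\begin{enumerate}
\item[(I1)] $\kappa/(2n)\le p_r(B)\le2/(\kappa n)$ for all admissible $B\in\cL_k(A_r)$.
\item[(I2)] Every load $\Lambda_j(G)$ with $\min\{j,|G|\}\ge k$ is within $(g+1)\eta$ of its nominal value, and within $n^{-3/2}$ of it if $|G|=j+g$.
\item[(I3)] If $k\ge a$ and $\cP=\{A_r:r\in S_k\}$, then $(\cP,\cV_k,\cV_{k+1})$ is $c_0$-rich, and at most $n^{1/8}$ rows of $S_k$ have the same position.
\end{enumerate}

To start, sample the positions $A_r=C_r(a-3)$ independently, and let $p_r=K_r(A_r,\cdot)$. A row contributes $O(n^{-2})$ to any load, and $O(n^{-g})$ if $|G|=j+g$. By Lemma \ref{conc}(i) and the union bound, we may assume that these loads are within $n^{-1/4}$ and $n^{-3}$ of their nominal values, respectively.

During step $k$, the plan of $r$ moves to level $k$ according to a distribution $x_r$, moves to level $k+1$ with transition probabilities $Q_r$, and then follows $K_r$. Initially $x_r=p_r$ and $Q_r=K_r$. When we fix $B$ as the $k$-set of $r$, we say that $r$ \textit{settles} at $B$, and $x_r$ becomes the point mass at $B$. The next step will start with $p_r=Q_r(B,\cdot)$. We will keep $Q_r$ supported on admissible sets, and change its entries by a total of
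\begin{equation}\label{budget}
O(\eta/n)+O_\eta(n^{-9/8})\le\kappa/(2n).
\end{equation}
In particular, $Q_r$ stays nonnegative and (I1) is preserved.

Call $\Lambda_j(G)$ \textit{pending} if $\min\{j,|G|\}\ge k+1$. A pending load depends only on the distributions $x_rQ_r$. It can be written as
\begin{equation}\label{load}
\sum_{r,B}x_r(B)\varphi(r,B),
\end{equation}
where $\varphi(r,B)$ is the contribution of $r$ if it settles at $B$. We call the load \textit{near} if $d=|G|-k\le g$. In this case $\varphi=O(n^{-d})$, and $\varphi(r,B)=0$ unless $B\subset G$. The other pending loads are \textit{far}, and for them $\varphi=O(n^{-g})$. For $|G|\le j$ this follows by conditioning on the plan $g$ levels below $G$, and for $|G|=j+g$ we have $\varphi\le1/|\cL_j(G)|$.

We will carry out step $k$ so that near loads change by at most $\eta$ and far loads by $O_\eta(n^{-3})$. A load is near in at most $g$ steps, and never if $|G|=j+g$. So this will preserve (I2).

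Let $U$ denote the current set of unsettled rows of $S_k$, and $\cP$ the family of their positions. Let $\cV$ consist of the members of $\cV_k$ at which no row of $S_k$ has settled. The step has three phases. If $k<a$, we only perform the first round of Phase II, taking $U=\cV=\emptyset$ and omitting everything that concerns $U$ and $\cV$.

\medskip
\textbf{Phase I.} Put $f(B)=\sum_{r\in U}x_r(B)-\one_\cV(B)$. This function has sum zero, and $\|f\|=O(\eta)$ by (C), (I2) and Lemma \ref{norm}. Decompose $f$ by Lemma \ref{route}(i). For each $A\in\cP$, subtract $f_A$ from $x_r$ for one row $r\in U$ at position $A$. Then adjust $Q_r$ by Lemma \ref{swap} so that $x_rQ_r$ is unchanged. We call this operation \textit{balancing}. It makes the matrix $(x_r(B))$ on $U\times\cV$ doubly stochastic and changes no pending load.

Here the entries of $x_r$ and $Q_r$ change by $O(\eta/n)$. For small $\eta$ we therefore have $p_r/2\le x_r\le2p_r$. Together with (I2) this gives, if $a\le k+1\le b$,
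\begin{equation}\label{next}
\sum_{r\in S_{k+1}}x_r(B)=O(1)\ \text{ for }B\in\cL_k,\qquad
\sum_{r\in S_{k+1}}x_r(B)=\Omega(1)\ \text{ for }B\in\cV_k,
\end{equation}
with constants independent of $c_0$ and $\eta$. These bounds also hold for $k=a-1$, where $x_r=p_r$.

\medskip
\textbf{Phase II.} This phase consists of $T$ rounds. After $t$ rounds we will have:
\begin{itemize}
\item $(x_r(B))$ is doubly stochastic on $U\times\cV$, and $x_r(B)=\Theta_\eta(1/n)$ for all $r\in U$ and $B\in\cV\cap\cL_k(A_r)$;
\item $(\cP,\cV,\cV_{k+1})$ is $2^{-t}c_0$-rich;
\item $|\cV\cap\cL_k(D)|\le0.95^t(k+1)$ for all $D\in\cL_{k+1}$.
\end{itemize}
These hold for $t=0$. We describe round $t+1$.

Independently, each $r\in U$ picks $B$ with probability $x_r(B)/10$, and picks nothing with probability $9/10$. It settles at the set it picked if no other row of $U$ picked that set. In the first round, each row $r\notin S_k$ also picks a set independently according to $x_r$, and settles there unconditionally.

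Let $U'$ and $\cV'$ be the new values of $U$ and $\cV$, and put $s_r=\sum_{B\in\cV'}x_r(B)$. For a row that settles, let $x'_r$ be the corresponding point mass. For $r\in U'$ let
\begin{equation}\label{xprime}
x'_r(B)=x_r(B)\left(\frac{\one_{\cV'}(B)}{\max\{s_r,1/2\}}+\max\{1-2s_r,0\}\right).
\end{equation}
This is a probability distribution bounded by $3x_r$. If $s_r\ge1/2$, it is $x_r$ conditioned on $\cV'$.

\smallskip
\textit{Concentration.} The \textit{state} of $r\in U$ records whether it settles. The \textit{state} of a $k$-set records which row of $U$, if any, settles there. In the first round it also records whether some row of $S_{k+1}\setminus S_k$ picks it.

Fix an outcome. Resampling one row changes at most five states. Moreover, for any given state, the probabilities that it changes on resampling $r$ have sum $O(1)$ over all $r$. Indeed, the total probability of a relevant row arriving at a set $B$ is $O(1)$, by double stochasticity and \eqref{next}. A row leaving $B$ matters only if it is one of at most two rows of $U$ that picked $B$, or the only row of $S_{k+1}\setminus S_k$ that did. The state of a row changes only if that row is resampled, or through such an arrival or departure at the set it picked.

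Let $Z$ be a function of the states that changes by at most $w_v$ when only the state of the row or set $v$ is altered. By the Cauchy--Schwarz inequality and Lemma \ref{conc}(ii),
\begin{equation}\label{c1}
\PP(|Z-\EE Z|>u)\le2\exp\Big(-\Omega\Big(u^2\Big/\sum_vw_v^2\Big)\Big).
\end{equation}
Consider $Z=\sum_{r\in U,B}x'_r(B)\varphi(r,B)$, where $0\le\varphi(r,B)\le m(B)$. We express the terms of the settling rows through the states of the sets, and the other terms through \eqref{xprime}. With $M(r)=\sum_Bx_r(B)m(B)$, we can then take
\[
w_r=3M(r),\qquad w_B=3m(B)+6\sum_{r\in U}x_r(B)M(r).
\]
A doubly stochastic matrix does not increase Euclidean norms, so for this $Z$ we have
\begin{equation}\label{c2}
\sum_vw_v^2=O\Big(\sum_Bm(B)^2\Big).
\end{equation}

\smallskip
\textit{Removing the bias.} Put $q=1-e^{-0.1}/10\in(0.9,0.91)$. A row $r\in U$ settles at $B$ with probability
\[
\frac{x_r(B)}{10}\prod_{s\in U-r}\Big(1-\frac{x_s(B)}{10}\Big)=(1-q+O_\eta(1/n))x_r(B).
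\]
Similarly, distinct rows $r,s\in U$ settle at distinct sets $B,B'$ with probability $((1-q)^2+O_\eta(1/n))x_r(B)x_s(B')$. Summing these estimates, we see that each of the events $r\in U'$ and $B\in\cV'$ has probability $q+O_\eta(1/n)$, and their intersection has probability $q^2+O_\eta(1/n)$. By \eqref{c1}, $|s_r-q|\le n^{-1/4}$ except with probability $\exp(-\Omega_\eta(\sqrt n))$. Hence $y_r=\EE x'_r$ satisfies
\begin{equation}\label{bias}
y_r(B)=\big(1-q+q^2/q+O_\eta(n^{-1/4})\big)x_r(B)=\big(1+O_\eta(n^{-1/4})\big)x_r(B).
\end{equation}

Before sampling, we use Lemma \ref{swap} to replace $Q_r$ by $Q'_r$ with $y_rQ'_r=x_rQ_r$. The entries change by $O_\eta(n^{-5/4})$. For rows outside $S_k$ we have $y_r=x_r$, and no change is needed. Now define the functions $\varphi$ in \eqref{load} using $Q'_r$. Then the expected new value of every pending load is \textit{exactly} its old value.

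\smallskip
\textit{Local requirements.} We want an outcome with the following properties.
\begin{enumerate}[(1)]
\item For $r\in U$ and $B\in\cV$, both $s_r$ and $\sum_{s\in U'}x_s(B)$ are within $n^{-1/4}$ of $q$.
\item For $D\in\cL_{k+1}$, we have $|\cV'\cap\cL_k(D)|\le0.95^{t+1}(k+1)$.
\item Each instance of (a), (b) and (c) for $(\cP,\cV,\cV_{k+1})$ keeps at least half of its witnesses.
\item Each near load changes by at most $n^{-1/4}$.
\item In the first round, if $a\le k+1\le b$, at most $n^{1/8}-1$ rows of $S_{k+1}\setminus S_k$ settle at any one set.
\item In the first round, if $a\le k+1\le b$, for all $D\sim D'$ in $\cL_{k+1}$ there are at least $c_0n$ elements $z\in D\cap D'$ such that $(D\cup D')-z\in\cV_{k+1}$ and rows of $S_{k+1}$ settle at both $D-z$ and $D'-z$.
\end{enumerate}

Each single instance of these fails with probability at most $\exp(-n^{1/9})$. For (1) and (2) this follows from \eqref{c1}. For (3), fix one row of $U$ at each position in $\cP$. A witness survives if at most three specified rows and sets remain in $U'$ and $\cV'$, which has probability at least $0.7$. Different witnesses use different rows and sets, so \eqref{c1} applies with $\sum w_v^2=O(n)$. For (4), use \eqref{c2} with $\sum m(B)^2=O(n^{-d})$ for the rows in $U$, and Lemma \ref{conc}(i) for the rows outside $S_k$. For (5), use \eqref{next} and Lemma \ref{conc}(i).

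For (6), condition (A) gives at least $k/2$ elements $z\in D\cap D'$ such that $B=D-z$ and $B'=D'-z$ are in $\cV_k$ and $(D\cup D')-z\in\cV_{k+1}$. Fix such a $z$. For distinct $r,s\in S_{k+1}$, consider the event that $r$ picks $B$, $s$ picks $B'$, and no other row of $S_k\cup S_{k+1}$ picks either set. These events are disjoint and have probabilities $\Omega(x_r(B)x_s(B'))$. By \eqref{next}, their union has probability $\Omega(1)$. So the count in (6) has mean $\Omega(n)$, with a constant independent of $c_0$ and $\eta$. We choose $c_0\le\eps/4$ so that this mean is at least $2c_0n$, and apply \eqref{c1}.

Each instance of (1)--(6) is determined by the rows whose positions are within bounded Hamming distance of one set, and $n^{O(1)}$ instances belong to any one set. So each instance is mutually independent of all but $n^{O(1)}$ others.

\smallskip
\textit{Global requirements.} We also need to control the far loads and the sums
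\begin{equation}\label{cur}
\frac1{|\cL_k(G)|}\sum_{r\in U}\ \sum_{B\in\cL_k(G)}x'_r(B)\qquad(G\in\cL_{k+g}).
\end{equation}
Apart from the constant terms of rows settled earlier, each of these has the form $\sum x'_r(B)\varphi(r,B)$, with mean $O(1)$ and $0\le\varphi\le\beta=O(n^{-g})$. Using binary expansion, write $\varphi=\beta\sum_{i=1}^{2n}2^{-i}\one_{F_i}$ plus a remainder in $[0,\beta4^{-n}]$. Here $F_i$ is a set of pairs $(r,B)$ with $x_r(B)>0$. For each of the $2^{O(n)}$ sets $F$ obtained in this way, we require
\begin{equation}\label{glob}
|x'(F)-y(F)|\le n^{-3}y(F)+n^{12},
\end{equation}
where $x'(F)=\sum_{(r,B)\in F}x'_r(B)$ and $y(F)=\EE x'(F)$. These inequalities ensure that all far loads and all sums \eqref{cur} are within $O(n^{-3})$ of their means.

We have $|F|=O_\eta(ny(F))$. Apply \eqref{c1} and \eqref{c2}, with $\sum m(B)^2\le|F|$, to the rows in $U$, and Lemma \ref{conc}(i) to the others. This shows that \eqref{glob} fails with probability at most $\exp(-n^{-9}|F|-n^3)$. Also, \eqref{glob} is mutually independent of all but $n^{O(1)}|F|$ instances of (1)--(6).

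In Lemma \ref{lll}, give the failure of a local requirement weight $\exp(-n^{1/10})$, and the failure of \eqref{glob} weight $\exp(-n^2)$. The latter weights have sum $o(1)$. So the product in that lemma is at least $1/2$ for a local requirement, and at least $\frac12\exp(-n^{-9}|F|)$ for \eqref{glob}. Therefore some outcome meets all requirements, and we fix one.

\smallskip
\textit{Balancing again.} By (1), the function $f(B)=\sum_{r\in U}x'_r(B)-\one_\cV(B)$ vanishes outside $\cV'$ and is $O(n^{-1/4})$ pointwise. Its expectation was $f^*=\sum_{r\in U}(y_r-x_r)$. Both functions have sum zero. By \eqref{bias} and our control of \eqref{cur}, we have $[f-f^*]=O_\eta(n^{-1/4})$. Furthermore,
\[
\langle f^*,\psi\rangle=\sum_{r\in U}\sum_{B,B'}(y_r(B)-x_r(B))\,x_r(B')\,(\psi(B)-\psi(B')).
\]
Only rows at position $B\cap B'$ contribute to a pair $B\sim B'$, and there are at most $n^{1/8}$ of them by (I3). So \eqref{bias} gives $\|f^*\|=O_\eta(n^{-1/8})$. By Lemma \ref{norm}, also $\|f\|=O_\eta(n^{-1/8})$.

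We now replace $U,\cV,x,Q$ by $U',\cV',x',Q'$. The new triple $(\cP,\cV,\cV_{k+1})$ is $2^{-t-1}c_0$-rich by (3), so we can balance as in Phase I. This changes the entries of $x$ and $Q$ by $O_\eta(n^{-9/8})$ and changes no pending load. All three properties now hold for $t+1$.

\medskip
\textbf{Phase III.} After $T$ rounds, let $X=(x_r(B))$ be the doubly stochastic matrix on $U\times\cV$. The entry of $X^{\mathsf T}X$ at any link is $\Omega_\eta(n^{-2})$. By Lemmas \ref{route}(ii) and \ref{spec}(ii), the second singular value of $X$ is at most $1-\Omega_\eta(n^{-2})\le1-n^{-3}$.

Apply Lemma \ref{perm} to the functions $\varphi/\beta$ of the far loads, and settle the rows of $U$ according to the resulting bijection from $U$ to $\cV$. The far loads change by $O(n^{-3})$. Both before and after this phase, the rows of $U$ contribute at most
\[
|\cV\cap\cL_k(G)|\cdot O(n^{-d})=O(0.95^T)
\]
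to a near load $\Lambda_j(G)$. We choose $T$ so that this is at most $\eta/2$.

Over the whole step, near loads have changed by at most $Tn^{-1/4}+\eta/2\le\eta$ and far loads by $O_\eta(n^{-3})$, and \eqref{budget} has been respected. Thus (I1) and (I2) hold for the next step. In (I3), the bound on equal positions follows from (5), condition (a) follows from (6), and conditions (b) and (c) follow from (A).

Each member of $\cV_k$, $a\le k\le b$, receives exactly one row of $S_k$. After step $b$ we extend the chains arbitrarily to maximal ones.
\end{proof}

\subsection{The outer levels}

Let $R_0,\dots,R_n$ be as in Theorem \ref{ranks}. Put $R^*_k=\bigcup_{j\le k}(R_j\cup R_{n-j})$ and $R^*=R^*_{a-1}$. The rows of $R^*$ receive their chains first. For $a\le k\le b$ let
\[
\rho(k)=\min\{k-a,b-k\},\qquad\delta_k=9\eps(2/3)^{\rho(k)}.
\]

\begin{lemma}\label{outer}
There are maximal chains $C_r$, $r\in R^*$, with the following properties.

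(i) For $k<a$ and for $k>b$, the map $r\mapsto C_r(k)$ is a bijection from $R_k$ to $\cL_k$.

(ii) For $a\le k\le b$, the sets $C_r(k)$, $r\in R^*$, are distinct. If $d=\big||A|-k\big|\ge1$, then they form at most a $12\delta_k+O(n^{1/2-\min\{d,g\}})$ proportion of $\cL_k(A)$.
\end{lemma}

\begin{proof}
By induction on $k<a$, we assign disjoint $k$-sets $A_r(k)$ and $A'_r(k)$ to each $r\in R^*_k$, containing the sets assigned to $r$ earlier. We require that $r\mapsto A_r(k)$ maps $R_k$ bijectively onto $\cL_k$, that $r\mapsto A'_r(k)$ maps $R_{n-k}$ bijectively onto $\cL_k$, and that neither map takes any value more than three times on $R^*_k$. The case $k=0$ is trivial.

Let $k\ge1$, and consider first the rows of $R^*_{k-1}$. Add to $A_r(k-1)$ a uniformly random element outside $A_r(k-1)\cup A'_r(k-1)$. The expected number of rows producing a given $k$-set is at most $3k/(n-2k)\le4\eps$. By Lemma \ref{sparse}, we can choose the resulting sets $A_r(k)$ to be distinct, with each $(k-1)$-set contained in at most $50\eps n$ of them. By double counting, they include at most a tenth of the $k$-subsets of any $(n-k)$-set. Then choose the sets $A'_r(k)$ in the same way, avoiding $A_r(k)$.

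The sets still to be covered are
\[
\cA=\cL_k\setminus\{A_r(k):r\in R_k\cap R^*_{k-1}\},\qquad
\cA'=\cL_k\setminus\{A'_r(k):r\in R_{n-k}\cap R^*_{k-1}\}.
\]
Let $H$ be the regular bipartite graph on two copies of $\cL_k$ that joins disjoint sets. We claim that it has a matching of size $\min\{|\cA|,|\cA'|\}$ between $\cA$ and $\cA'$.

If not, K\H onig's theorem gives $\cI\subseteq\cA$ and $\cI'\subseteq\cA'$ with no edge between them and $|\cI|+|\cI'|>\max\{|\cA|,|\cA'|\}$. By symmetry assume $|\cI|\le|\cI'|$, and put $\alpha=|\cI|/N_k>0$. After taking complements on one side, Lemma \ref{spec}(i) applies to $H$ with the factor $k/(n-k)\le0.1$. It gives $\alpha\le0.1$. At least $9/10$ of the edges at each member of $\cI$ end in $\cA'\setminus\cI'$, which is smaller than $\cI$. A second application of the lemma gives $0.9\alpha\le\alpha^2+0.1\alpha$, a contradiction.

We have $|R_k\setminus R^*_{k-1}|=|\cA|$ and $|R_{n-k}\setminus R^*_{k-1}|=|\cA'|$. Give each new row in $R_k\cap R_{n-k}$ its own edge of the matching. Distribute the unused members of $\cA$ to the other new rows of $R_k$, and those of $\cA'$ to the other new rows of $R_{n-k}$. Each of these rows gets its second set from a fixed perfect matching of $H$. Each of the two maps now takes any value at most once on the old rows, once as a member of $\cA$ or $\cA'$, and once as a second set. This completes the induction.

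For $k<a$ put $C_r(k)=A_r(k)$ and $C_r(n-k)=[n]\setminus A'_r(k)$ where these are defined, and extend arbitrarily towards $\emptyset$ and $[n]$. This gives (i).

For the levels $a,\dots,b$, take independent uniformly random saturated chains between $C_r(a-1)$ and $C_r(b+1)$. Let $a\le k\le n/2$ and $i=k-a+1$. The expected number of these chains containing a given $k$-set is at most
\[
3\binom ki\Big/\binom{n-2a+2}i\le3\Big(\frac k{n-2a+2}\Big)^i\le\delta_k.
\]
The last inequality holds since the fraction is at most $3\eps$ for $i\le\eps n$, and is always at most $0.6$. The same bound holds for $k\ge n/2$ by symmetry.

As $\sum\delta_k\le54\eps$, Lemma \ref{sparse} applies. For $d\le g$ we have $|\cL_k(A)|=\Omega(n^d)$, so (ii) follows. For $d>g$, average over the sets comparable with $A$ that lie $g$ levels from level $k$ on the side of $A$.
\end{proof}

\subsection{Prescribed ranks and sizes - Theorems \ref{ranks} and \ref{griggs}}

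\begin{thmn}[\ref{ranks}]
Let $n$ be sufficiently large, and let $R_0,\dots,R_n$ be subsets of a finite set $R$ with $|R_k|=\binom nk$. Then there are maximal chains $C_r$, $r\in R$, such that for every $k$ the map $r\mapsto C_r(k)$ is a bijection from $R_k$ to $\binom{[n]}k$.
\end{thmn}

\begin{proof}
Rows in none of the sets $R_k$ may be ignored. Fix the chains given by Lemma \ref{outer}. For $a\le k\le b$ put
\[
\cO_k=\{C_r(k):r\in R_k\cap R^*\},\qquad\cV_k=\cL_k\setminus\cO_k,\qquad S_k=R_k\setminus R^*.
\]
Then $|S_k|=|\cV_k|$. It suffices to find random chains for the remaining rows that satisfy the hypotheses of Theorem \ref{round}.

For $|A|\ne k$, let $u_k(A)$ be the proportion of $\cL_k(A)$ that lies in $\cO_k$. This is the probability that a uniformly random maximal chain through $A$ meets $\cO_k$. Put $\gamma=700\eps$. Lemma \ref{outer} gives
\begin{equation}\label{gamma}
\sum_{a\le k\le b,\ k\ne|A|}u_k(A)\le648\eps+o(1)\le\gamma
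\end{equation}
for all $A$. In particular, (A) holds and $|\cV_k|\ge(1-\gamma)N_k$.

Let $h=\lceil\ln^2n\rceil$ and $I=\{k\in[a,b]:\rho(k)<h\}$. We first avoid $\cO_k$ for $k\in I$, then correct the resulting errors, and finally avoid the other families $\cO_k$. We will use that $N_{j+1}\le2\eps N_j$ for $j\ge b-2h$, and the symmetric bound for the low levels.

\medskip
\textbf{Avoiding $\cO_k$ for $k\in I$.} Let $\pi_r$ be the uniform distribution on the maximal chains that avoid $\cO_k$ for all $k\in I$ with $r\in S_k$. This is the distribution of a Markov chain. Put $\cW_j=\cV_j$ for $j\in I$, and $\cW_j=\cL_j$ otherwise. By \eqref{gamma}, each $B\in\cW_j$ lies on a chain drawn from $\pi_r$ with probability $(1\pm2\gamma)/N_j$.

For any choice of distributions, define the \textit{error} on level $j\in[a,b]$ by
\[
e_j(B)=\sum_{r\in S_j}\PP(C_r(j)=B)-|\cV_j|/|\cW_j|\qquad(B\in\cW_j).
\]
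It has sum zero for all distributions considered below. At most $M=N_{a+h}$ rows belong to $\bigcup_{k\in I}S_k$, and for all other rows $\pi_r$ is uniform. So for the distributions $\pi_r$ we have
\begin{equation}\label{base}
N_j\max|e_j|\le\min\{5\gamma N_j,M\}.
\end{equation}

\medskip
\textbf{Correcting the errors.} Let $m=\floor{n/2}$. For $t=b,b-1,\dots,b-2h$ in turn, we remove the current error $e_t$ using the rows in $E_t=S_t\setminus\bigcup_{j>t}S_j$. Note that $|E_t|\ge N_t/2$. Put $\theta_t=\max|e_t|$.

Fix $r\in E_t$, and let $\nu$ be the joint distribution of $(C(m),C(t))$ under $\pi_r$. We claim that there is a function $\omega$ on $\cL_m\times\cW_t$ with $|\omega|\le7\theta_t$ such that, for all $A$ and $B$ respectively,
\begin{equation}\label{flow}
\sum_B\nu(A,B)\omega(A,B)=0,\qquad\sum_A\nu(A,B)\omega(A,B)=-e_t(B)/|E_t|.
\end{equation}
This asks for a flow with given demands in the bipartite graph with capacities $7\theta_t\nu$. By the max-flow min-cut theorem, it is enough to compare the demand across each cut with its capacity.

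Choose the side of the cut whose densities $\alpha$ in $\cL_m$ and $\beta$ in $\cL_t$ satisfy $\alpha+\beta\le1$. Its total demand is at most $2\theta_t\beta$ in absolute value. By Lemma \ref{spec}(i), a uniformly random maximal chain has exactly one member on this side with probability at least
\[
\alpha+\beta-2\alpha\beta-0.2\sqrt{\alpha\beta}\ge0.4(\alpha+\beta).
\]
By \eqref{gamma}, chains outside the support of $\pi_r$ account for at most $\gamma(\alpha+\beta)$ of this. So the cut has capacity at least $7\theta_t\cdot0.3\beta\ge2\theta_t\beta$, which proves the claim.

Now add the signed measure $\omega(C(m),C(t))\pi_r(C)$ to the distribution of $r$, for every $r\in E_t$. By \eqref{flow}, the total mass stays 1 and $e_t$ becomes zero. The errors on levels $j\le m$ are unchanged, by \eqref{flow} and the Markov property. Those on levels $j>t$ are unchanged because $E_t\cap S_j=\emptyset$. On a level $m<j<t$ the error changes by at most $14\theta_tN_t/N_j$. With \eqref{base} we get
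\[
\theta_tN_t\le\min\{5\gamma N_t,M\}+14\sum_{t<j\le b}\theta_jN_j.
\]
By induction, $\theta_t\le10\gamma$ and $\sum_t\theta_tN_t\le15^{2h+1}M$.

We correct the levels $a,a+1,\dots,a+2h$ symmetrically, again adding signed measures defined from the original $\pi_r$. These corrections do not affect the errors on levels $j\ge m$. Each row is corrected at most twice, so its new distribution $\pi'_r$ is $(1\pm140\gamma)\pi_r$ pointwise. In particular, it is a probability distribution.

The errors on the corrected levels are now zero. On any other level $j\in[a,b]$ we have $N_j\ge(2\eps)^{-h}M$, so the error there is at most $15^{2h+2}(2\eps)^h\le n^{-g}$. For $j\notin I$ we also have $|\cO_j|/N_j=u_j(\emptyset)=O(n^{1/2-g})$. Hence, under the distributions $\pi'_r$,
\begin{equation}\label{almost}
\sum_{r\in S_j}\PP(C_r(j)=B)=1+O(n^{-10})\qquad(a\le j\le b,\ B\in\cV_j).
\end{equation}

\medskip
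\textbf{Avoiding the other families $\cO_k$.} Let $C_r$ have distribution $\pi'_r$ conditioned on all members of the chain being admissible for $r$. The excluded event has probability at most $2\sum_{k\in[a,b]\setminus I}u_k(\emptyset)=O(n^{-10})$. So every admissible maximal chain has probability between $0.9/n!$ and $1.1/n!$. By \eqref{gamma}, at least a $1-2\gamma$ proportion of the maximal chains through two consecutive admissible sets are admissible. This proves (B).

To check (C), put $v(B)=\sum u_k(B)$, summed over $k\in[a,b]\setminus I$ with $k\ne|B|$. By \eqref{almost}, we have $|f_j(B)|=O(v(B)+n^{-10})$. For $k\notin I$, Lemma \ref{outer} gives
\[
u_k(A)=O\big(n^{1/2-\min\{d,g\}}\big),\qquad d=\big||A|-k\big|.
\]
Thus $v(B)=O(n^{-1/2})$. Now let $G\in\cL_{j+g}$, and consider the mean of $u_k$ on $\cL_j(G)$.
\begin{itemize}
\item If $k<j$, the mean equals $u_k(G)=O(n^{1/2-g})$.
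\item The terms with $k\ge j+4$ have sum $O(n^{-7/2})$ at every $B\in\cL_j$.
\item If $j<k\le j+3$, the mean is $\PP(Y\in\cO_k)$, where $Y$ is a random $k$-superset of a random $j$-subset of $G$. Given $J=Y\setminus G$, the set $Y$ is uniform among the members of $\cL_k(G\cup J)$ that contain $J$. These are more than half of $\cL_k(G\cup J)$. So the conditional probability is at most $2u_k(G\cup J)=O(n^{7/2-g})$.
\end{itemize}
Therefore $\bar f_j(G)=O(n^{-3})$ and $[f_j]=O(n^{-1/2})$. This proves (C), and Theorem \ref{round} completes the proof.
\end{proof}

\begin{thmn}[\ref{griggs}]
Conjecture \ref{conj} holds for all sufficiently large $n$.
\end{thmn}

\begin{proof}
The Gale--Ryser theorem \cite{Gal,Rys} states that a 0--1 matrix with row sums $\mu_1\ge\dots\ge\mu_t$ and column sums $N_0,\dots,N_n$ exists if and only if the two totals agree and $\mu_1+\dots+\mu_j\le\sum_k\min\{j,N_k\}$ for all $j$. This is exactly our assumption on $\mu$.

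Let $R_k$ be the set of rows having a 1 in column $k$, and apply Theorem \ref{ranks}. The chains $\{C_r(k):k\text{ with }r\in R_k\}$ have sizes $\mu_r$ and partition $2^{[n]}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{symm}]
Arrange $\binom n{\floor{n/2}}$ rows on a cycle. Let the sets $R_k$ with $k<n/2$ be cyclic intervals of lengths $N_k$, each starting just after the previous one ends. Put $R_{n-k}=R_k$, and if $n$ is even, let $R_{n/2}$ contain all rows. The numbers of intervals containing any two rows differ by at most one, so Theorem \ref{ranks} gives the required partition.
\end{proof}

\end{document}
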